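\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{const}[thm]{Construction}

\renewcommand{\o}{{\mathcal O}}
\renewcommand{\a}{{\mathbb A}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\f}{{\mathbb F}}
\newcommand{\z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\pp}{{\mathfrak p}}
\newcommand{\Sy}{{\mathfrak S}}
\newcommand{\br}{\operatorname{Br}}
\newcommand{\pic}{\operatorname{Pic}}
\newcommand{\sel}{\operatorname{Sel}}
\newcommand{\sha}{\operatorname{Sha}}
\newcommand{\disc}{\operatorname{disc}}

\begin{document}

\title[Degree 0 conic bundles]{Quadratic twists and\\ unirationality of degree 0 conic bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
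\maketitle

Take polynomials $f_1,\dots,f_6\in\z[t]$ of degrees at most $2,2,2,3,3,4$ with $f_6(0)=0$, and form the surface
$$
S:=\bigl(f_1x^2+f_2xy+f_3y^2+f_4x+f_5y+f_6=0\bigr)\subset\a^3_{xyt}.
\eqno{(*)}
$$
It is a quartic with a double line at infinity, and the origin is a rational point on it. Projection to the $t$-line makes it a general pointed conic bundle with 8 singular fibers, that is, of degree $(K_S^2)=0$.

Koll\'ar and Mella \cite{KM} proved that a conic bundle with a rational point and at most 7 singular fibers is unirational. They singled out 8 singular fibers as the borderline case and left it open. We show that, over global fields, this case is governed by a standard conjecture on abelian varieties.

\begin{thm}\label{Q.thm}
Assume that the Jacobians of genus 3 hyperelliptic curves over $\Q$ have finite Tate--Shafarevich groups. Order the surfaces $(*)$ by the maximum of the absolute values of their coefficients. Then a positive proportion of them are unirational over $\Q$.
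\end{thm}

The surfaces that we treat are described in Theorem \ref{main.thm}. They are required only to have the generic Galois group and to satisfy some local conditions. No special curve is assumed to exist on them.

The proof finds a genus 1 fibration on a different birational model of $S$. Such a model exists once the Brauer class of the conic bundle dies on a curve $y^2=cP(t)$, where $P$ is the discriminant. If the class dies everywhere locally, the remaining obstruction lies in a Tate--Shafarevich group. We use the freedom in $c$ to remove the 2-torsion of that group.

Over function fields the local conditions come for free.

\begin{thm}\label{3fold.thm}
Let $p$ be odd and assume the Tate conjecture for divisors on surfaces over finite fields of characteristic $p$. Let $X\to\f_e$ be a conic bundle over a Hirzebruch surface, defined over $\bar\f_p$, with smooth and irreducible discriminant curve $\Delta$. Assume that $\Delta\to\p^1$ has degree 8 and that each of its fibers has at least 7 points. Then $X$ is unirational.

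In particular, a conic bundle over $\p^2_{\bar\f_p}$ whose discriminant is a general curve of degree 9 is unirational.
\end{thm}

The local part of the argument also gives an unconditional result on the surfaces studied in \cite{KM}.

\begin{thm}\label{wa.intro.thm}
Let $S$ be a conic bundle with 7 singular fibers over a number field $k$. Then $S(k)$ is dense in $\prod_v S(k_v)$, where $v$ runs through all odd places of good reduction. Every conic bundle over $k$ with a $k$-point and at most 7 singular fibers satisfies weak approximation away from finitely many places.
\end{thm}

Theorem \ref{wa.thm} is more precise and includes a criterion for weak approximation at all places.

\begin{say}[Connection with earlier work]
Conic bundles with a point are unirational over local fields \cite{Yan}. Over number fields, the known unirational examples with 8 singular fibers have some extra structure. Mestre \cite{Mes} treats constant residues. Casarotti, Gammelgaard and Massarenti \cite{CGM} construct Zariski dense sets of unirational examples, mainly over $C_1$ fields; in the family $(*)$ these have a bitangent plane. Schinzel's hypothesis implies that rational points on a conic bundle are Zariski dense as soon as there is one \cite{CTSD}, but that argument produces no rational multi-sections. I know of no earlier result, conditional or not, that gives unirationality for a positive proportion of the surfaces $(*)$.

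For at most 5 singular fibers, the closure of the set of rational points is described in \cite{SS}. Demeio and Streeter \cite{DS} proved weak approximation away from an unspecified finite set for general del~Pezzo surfaces of degrees 1 and 2 with a conic bundle and a rational point. Theorem \ref{wa.intro.thm} removes the generality assumption and identifies the set. Its proof combines the map $\operatorname{Sym}^N(S)\dashrightarrow S$ of \cite{KM} with a simple form of Salberger's approximation of 0-cycles \cite{Sal}.
\end{say}

\begin{say}[Connection with Kummer varieties]
Tate--Shafarevich groups are known to obstruct local-global principles for quadratic forms over function fields; see for instance \cite{PaS}. The method of shrinking a Selmer group by one prime twist at a time is due to Swinnerton-Dyer and to Mazur and Rubin \cite{MR}. Harpaz and Skorobogatov \cite{HS} and Morgan \cite{Mor} used it to find rational points on Kummer varieties, and Section \ref{twist.sec} follows their strategy. A point on the relevant Kummer threefold would determine the Brauer class of $S$ only up to a constant. So we work with the Brauer class directly, and twist only by primes at which it is trivial.
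\end{say}

\begin{say}[What remains open]
The degree 0 case is not settled in full. Theorems \ref{Q.thm} and \ref{3fold.thm} are conditional, although for each surface only one Jacobian, of 2-Selmer rank at most 1, is involved. Our local condition can also fail. This happens, for instance, when the quadratic form defining $S$ is positive definite for one real $t$ and negative definite for another. Nothing is proved here about unirationality for 9 or more singular fibers.
\end{say}

\section{Conic bundles and ternary forms}

All fields have characteristic $\neq2$, except possibly the residue fields of local fields. A place is {\it odd} if it is finite with odd residue characteristic.

\begin{defn}[Ternary forms]\label{forms.defn}
A {\it ternary form} over a field or a discrete valuation ring is a rank 3 vector bundle $V$ on $\p^1$ with a quadratic form $q:V\to\o(\epsilon)$, where $\epsilon\in\{0,1\}$. We write $b(x,y):=q(x+y)-q(x)-q(y)$, and $q_\tau$ for the form on the fiber over $\tau$. If locally $q=\sum_{i\le j}q_{ij}x_ix_j$, the {\it discriminant} is
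$$
P:=q_{11}q_{23}^2+q_{22}q_{13}^2+q_{33}q_{12}^2-q_{12}q_{13}q_{23}-4q_{11}q_{22}q_{33}.
$$
It is a binary form of degree $n=3\epsilon-2\deg V$. We say that $q$ has {\it reduced fibers} if every geometric fiber of $(q=0)$ is a smooth conic or a pair of distinct lines. The formula shows that $P\in{\mathfrak m}_\tau^2$ at any closed point $\tau$ where this fails. Thus the fibers are reduced if the divisor $(P=0)$ is regular.

Over a field $k$, the conic bundles $S\to\p^1$ with $n$ singular fibers are the surfaces $(q=0)$ with $P$ separable of degree $n$. Let $\alpha\in\br k(t)$ be the class of the generic fiber. It is ramified only at the roots $\theta$ of $P$. If $a\in k(\theta)^*$ represents its residue, then the two lines over $\theta$ are defined over $k(\theta,\sqrt a)$. By Faddeev's exact sequence \cite[Sec.1.5]{CTS}, $\alpha$ is constant if all residues are trivial, and the product of the norms of the residues is always a square.

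The last fact says that the Galois group acts on the $2n$ lines through the group $W$ of even permutations that preserve the $n$ pairs. This is the Weyl group of type $D_n$. Choosing one line in each pair gives a subgroup $\Sy_n\subset W$.
\end{defn}

\begin{defn}[Admissible constants]
Let $h\neq0$ be a binary form of degree $\epsilon$ that is prime to $P$. Let $C_h$ be the smooth projective curve $y^2=hP$ and $J_h$ its Jacobian.

Let $k$ be a global field and $v$ a place. If $v$ is finite, a {\it model at $v$} is a ternary form over $\o_v$ that is isomorphic over $k_v$ to a scalar multiple of $q$.

For even $n$, a constant $c\in k_v^*$ is {\it admissible} if $q$ represents $c$ over $k_v(t)$ and $C_c$ has a divisor of odd degree over $k_v$. Rescaling $q$ does not affect the existence of admissible constants.
\end{defn}

\begin{thm}\label{main.thm}
Let $k$ be a global field and $S\to\p^1$ a conic bundle with $n$ singular fibers, where $n\ge8$ is divisible by 4. Assume the following.
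\begin{enumerate}
\item The Galois group acts on the $2n$ lines as the full group $W$.
\item At some odd place $v_0$ there is a model with $v_0(\disc P)=1$.
\item At every place there is an admissible constant.
\end{enumerate}
Then there is a $c\in k^*$ such that $J_c$ has 2-Selmer rank $\le1$ and the following holds. If $\sha(J_c)[2^\infty]$ is finite, then $S$ is birational over $\p^1$ to a surface
$$
y^2=A(t)x^2+B(t)x+C(t),\qquad \deg A,\ \deg B,\ \deg C\le n/2.
\eqno{(**)}
$$
If in addition $n=8$ and $S(k)\ne\emptyset$, then $S$ has a rational multi-section of degree $\le16$ and is unirational over $k$.
\end{thm}

Condition (3) is easy to test. By Corollary \ref{adm.cor} it holds at $v$ if there is a model with reduced fibers such that $P$ does not vanish on all of $\p^1(\f_v)$. It also holds at every odd place with $v(\disc P)\le1$.

\begin{say}[Proof of Theorem \ref{Q.thm}]
The surfaces $(*)$ are given by forms on $V=\o(-1)^2\oplus\o(-2)$ and are parametrized by $\a^{21}$. We use the two members
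\begin{align*}
q'&=\bigl((t-1)^2-7\bigr)x^2+(t-2)(t-3)y^2+t(t-4)(t-5)(t-6)z^2,\\
q''&=x(t^2y+z)+t^4z^2.
\end{align*}

First we check that the generic Galois group $\Gamma$ is $W$. Evaluation at 3 distinct nonzero values of $t$ maps $\a^{21}$ linearly onto the space of triples of quadratic forms. The variety of rank 2 forms with a chosen line is irreducible. Hence $\Gamma$ is transitive on ordered triples of lines in distinct fibers. Specializing to $q'$ shows that its image in $\Sy_8$ contains a transposition, so this image is $\Sy_8$.

The kernel of $\Gamma\to\Sy_8$ is an $\Sy_8$-stable group of even sign changes. So either $\Gamma=W$ or the kernel has order $\le2$. In the second case the subgroup fixing 3 given fibers is an extension of $\Sy_5$ by a group of order $\le2$. Transitivity on triples makes $(\z/2)^3$ a quotient of this subgroup, which is impossible. Thus $\Gamma=W$, and by Hilbert's irreducibility theorem (\ref{main.thm}.1) holds outside a set of density 0.

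Forms congruent to $q'$ modulo $49$ satisfy (\ref{main.thm}.2) with $v_0=7$, hence also (\ref{main.thm}.3) at 7. For $p\ne7$ we require that modulo $p$ all fibers be reduced and $P$ be nonzero at some point of $\p^1(\f_p)$. The form $q''$ satisfies this for every $p$, since $(1{:}0{:}0)$ is a smooth point of each fiber and $P=t^8$. For $p>7$ the requirement fails only on a fixed closed subscheme of $\a^{21}_{\z}$, where some fiber is non-reduced or $P\equiv0$. This subscheme has codimension $\ge2$.

At the real place we take the cone over a small ball around $q''$. These forms are indefinite at every real point, so they represent $\pm1$ by Proposition \ref{local.prop}. At least one of the curves $C_{\pm1}$ has a real point.

By Ekedahl's sieve \cite[Lems.20--21]{PS}, the forms that meet all these requirements have positive density. Theorem \ref{main.thm} applies to all of them outside a set of density 0. \qed
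\end{say}

\begin{say}[Proof of Theorem \ref{3fold.thm}]
The lines in the singular fibers give an \'etale double cover $\tilde\Delta\to\Delta$. If it is trivial, then the Brauer class is unramified, hence zero, and $X$ is rational. So assume that $\tilde\Delta$ is connected. The generic fiber of $X\to\p^1$ is a conic bundle $S$ with 8 singular fibers over $k=\f_r(u)$, for a large power $r$ of $p$. By Tsen's theorem we may assume that $S(k)\ne\emptyset$.

At every place, $X$ provides a model with reduced fibers and $P\not\equiv0$. This gives (\ref{main.thm}.3) once $r>8$. Any branch point of $\Delta\to\p^1$ gives (\ref{main.thm}.2).

The geometric monodromy group of $\tilde\Delta\to\p^1$ is transitive and is generated by inertia elements, which are reflections in $W$. Seven of these reflections, chosen along a tree connecting the 8 fibers, generate a copy of $\Sy_8$ with 2 orbits on the lines. Some further reflection mixes the orbits, and together they generate $W$. Thus (\ref{main.thm}.1) holds.

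The Tate conjecture implies that $\sha(J_c)[2^\infty]$ is finite \cite{Tate}. Hence $S$ is unirational over $k$, and $X$ is unirational.

For a conic bundle over $\p^2$, blow up a general point of the degree 9 curve. The pull-back is split along the exceptional curve. Contracting one of the two families of lines over that curve gives a conic bundle over $\f_1$ as above. \qed
\end{say}

\section{Local representations}

\begin{lem}\label{split.lem}
The class $\alpha$ is unramified on $C_h$. It vanishes in $\br C_h$ iff $q$ represents $h$ over $k(t)$.
\end{lem}

Proof. The first claim holds since $C_h\to\p^1$ ramifies over every root of $P$. Next, $q$ represents $h$ iff $q\perp\langle-h\rangle$ is isotropic. This form has determinant $hP$ up to squares. A 4-dimensional form is isotropic iff it becomes so after adjoining a square root of its determinant; this follows from \cite[Thm.VII.3.1]{Lam}. Over $k(C_h)$ our form is similar to the norm form of $\alpha$. Finally, $\br C_h$ injects into $\br k(C_h)$. \qed

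\begin{prop}\label{local.prop}
Let $K$ be a local field. Assume that $q_\tau$ represents $h(\tau)$ for every finite extension $K'/K$ and every $\tau\in\p^1(K')$ with $h(\tau)P(\tau)\neq0$. Then $q$ represents $h$ over $K(t)$.
\end{prop}

Proof. Let $y\in C_h$ be a closed point over such a $\tau$. Over $K(y)$ the form $q_\tau\perp\langle-h(\tau)\rangle$ is isotropic with square determinant. So it is hyperbolic, $q_\tau$ is isotropic and $\alpha(y)=0$. These points generate $\pic C_h$.

For non-archimedean $K$, evaluation embeds $\br C_h$ into $\operatorname{Hom}(\pic C_h,\Q/\z)$; see \cite{Lic} and, in positive characteristic, \cite[Thm.9.2]{Sai}. For $K=\R$, a class in $\br C_h$ that vanishes at all real points is zero \cite{Witt}. Thus $\alpha$ vanishes on $C_h$ and Lemma \ref{split.lem} applies. \qed

\begin{lem}\label{fiber.lem}
Let $K$ be a non-archimedean local field with valuation $v$. Let $q_0$ be a quadratic form in 3 variables over $\o_K$, with discriminant $P_0\ne0$, whose reduction is a geometrically reduced conic.
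\begin{enumerate}
\item $q_0$ represents every unit.
\item $q_0$ is anisotropic iff its reduction is a conjugate pair of lines and $v(P_0)$ is odd.
\item $q_0$ represents every $u\in K^*$ such that $uP_0$ is not a square.
\end{enumerate}
\end{lem}

Proof. If the reduction has a smooth rational point, then $q_0$ is isotropic and represents everything. Otherwise the reduction is a conjugate pair of lines. Then $q_0\cong N\perp\langle d\rangle$, where $N$ is the norm form of the unramified quadratic extension and $v(d)=v(P_0)$. The nonzero values of $N$ are the elements of even valuation, which gives (1) and (2). Claim (3) holds since a 4-dimensional form over $K$ with non-square determinant is isotropic. \qed

\begin{cor}\label{adm.cor}
Let $n\geq 8$ be even and let $q$ be a model at $v$.
\begin{enumerate}
\item If $q$ has reduced fibers and $P(\tau)$ is a unit for some $\tau\in\p^1(\o_v)$, then $P(\tau)$ is admissible.
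\item If $v$ is odd and $v(\disc P)\le1$, then every unit is admissible.
\end{enumerate}
\end{cor}

Proof. In case (2) the divisor $(P=0)$ is regular, so the fibers are reduced in both cases. By (\ref{fiber.lem}.1) and Proposition \ref{local.prop}, $q$ represents every unit $c$ over $k_v(t)$. In case (1), $C_{P(\tau)}$ has a rational point. In case (2), $P$ has a simple root modulo $v$, so the reduction of $C_c$ is geometrically integral. It has smooth points of odd degree by the Weil bounds, and these lift. \qed

\section{Quadratic twists}\label{twist.sec}

In this section we keep the assumptions of Theorem \ref{main.thm}. We rescale $q$ so that the model at $v_0$ is isomorphic over $k_{v_0}$ to $q$ itself. Let $M$ be the field of definition of the $2n$ lines, so $\operatorname{Gal}(M/k)=W$.

All the $J_c$ have the same 2-torsion module $E$. It consists of the even subsets of the roots of $P$ modulo complementation. It is an irreducible $\f_2[\Sy_n]$-module of dimension $n-2$. Write $\sel(c)\subset H^1(k,E)$ for the 2-Selmer group of $J_c$. We view $H^1(W,E)$ as a subgroup of $H^1(k,E)$.

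\begin{lem}\label{group.lem}
\begin{enumerate}
\item If $\sigma\in\Sy_n$ is an $(n-2)$-cycle or an $n$-cycle, then $\dim E^\sigma=1$.
\item $\dim H^1(W,E)\le2$.
\item Some class in $H^1(W,E)$ is nonzero on the subgroup generated by an $n$-cycle.
\end{enumerate}
\end{lem}

Proof. For an $(n-2)$-cycle, the only nonzero fixed element is the pair of fixed roots. An $n$-cycle preserves no nontrivial subset, and it sends a subset to its complement only if the subset consists of every second root. Such a subset has even size $n/2$. This proves (1). It also shows that an $n$-cycle has no fixed point on the $E$-torsor of odd subsets modulo complementation, which proves (3).

The group $W$ is generated by $n$ reflections. A reflection $s$ interchanges a pair $\delta$ of roots, and $E^s=\delta^\perp$, $(s-1)E=\{0,\delta\}$. Let $f$ be a cocycle. Then $f(s)\in\delta^\perp$, and $(g-1)f(s)=(s-1)f(g)$ whenever $g$ commutes with $s$. So the class of $f(s)$ in $\delta^\perp/\delta$ is fixed by all permutations of the other $n-2$ roots. This module is the analog of $E$ for $n-2\ge6$ roots and has no nonzero invariants. Thus $f(s)\in\{0,\delta\}$. The space of cocycles therefore has dimension $\le n$, while the coboundaries have dimension $n-2$. \qed

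\begin{say}[Local Selmer conditions]\label{sel.say}
Fix a finite set of places $\Sigma$ that contains $v_0$ and all places that are not odd. We require that, outside $\Sigma$, the form $q$ is integral, $\disc P$ is a unit, and some fixed fiber of $S$ over $\p^1(k)$ has smooth reduction. Then $M$ is unramified outside $\Sigma$. Set $\Sigma':=\Sigma\setminus\{v_0\}$. We need two standard facts; compare \cite[Sec.4]{HS}.
\begin{enumerate}
\item If $v\notin\Sigma'$ and $v(c)$ is even, then the image of $J_c(k_v)$ in $H^1(k_v,E)$ is the unramified subgroup.
\item If $v\notin\Sigma$ and $v(c)$ is odd, then this image contains no nonzero unramified class.
\end{enumerate}
In (1) we may take $c$ to be a unit. Then $y^2=cP$ is a regular model with geometrically integral special fiber, so the N\'eron model of $J_c$ has connected fibers \cite[Sec.9.5]{BLR}. Hence $J_c(k_v^{\rm nr})$ is 2-divisible and the image is unramified. Both groups have order $|E(k_v)|$, so they agree.

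In (2), inertia acts on $J_c[2^\infty]$ by $-1$, so $J_c(k_v^{\rm nr})[2^\infty]=E$. Every class of $J_c(k_v)/2$ is thus represented by a point of $E$, and a nonzero point of $E$ is not divisible by 2 over $k_v^{\rm nr}$.
\end{say}

\begin{say}[Twisting primes]\label{primes.say}
Let $R$ be the maximal abelian extension of $k$ of exponent 2 that is unramified outside $\Sigma'$. By class field theory, $\operatorname{Gal}(R/k)$ is the quotient of the id\`ele group by $k^*$, the squares and $\prod_{v\notin\Sigma'}\o_v^*$; it is finite. The reflections in $W$ are all conjugate, so the maximal abelian subextension of $M/k$ is $k(\sqrt{\disc P})$. This ramifies at $v_0$. Therefore
$$
M\cap R=k.
\eqno{(\ref{primes.say}.1)}
$$
If $\pp\notin\Sigma$ splits in $R$, there is a $\pi_\pp\in k^*$ that is a square at all places of $\Sigma'$, has odd valuation at $\pp$, and has even valuation elsewhere.

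Suppose that $\pp\notin\Sigma$ has a Frobenius element in $\Sy_n\subset W$. Over $k_\pp$ all residues of $\alpha$ are trivial, so $\alpha$ is constant. It vanishes on a fiber with smooth reduction, so it is zero. Hence
$$
q \mbox{ represents every constant over } k_\pp(t).
\eqno{(\ref{primes.say}.2)}
$$
If the Frobenius also fixes a root of $P$, then every constant is admissible at $\pp$.
\end{say}

\begin{lem}\label{step.lem}
Let $c\in k^*$ have even valuation outside $\Sigma'$. Let $\pp\notin\Sigma$ split in $R$ and satisfy $\dim E(k_\pp)=1$. If some $\eta\in\sel(c)$ is nonzero at $\pp$, then
$$
\dim\sel(c\pi_\pp)=\dim\sel(c)-1.
$$
\end{lem}

Proof. By (\ref{sel.say}.1), the local conditions for $c$ and $c\pi_\pp$ agree away from $\pp$. The unramified subgroup $U\subset H^1(k_\pp,E)$ has dimension 1, so it is spanned by $\eta_\pp$. It is its own annihilator for the Tate pairing.

Let $\xi\in H^1(k,E)$ satisfy the local conditions away from $\pp$. The local pairings of $\xi$ and $\eta$ vanish away from $\pp$, hence also at $\pp$ by reciprocity. Thus $\xi_\pp\in U$ and $\xi\in\sel(c)$. By (\ref{sel.say}.2), $\sel(c\pi_\pp)$ is therefore the kernel of the surjection $\sel(c)\to U$. \qed

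\begin{prop}\label{twist.prop}
There is a $c\in k^*$ such that
\begin{enumerate}
\item $q$ represents $c$ over $k_v(t)$ for every $v$,
\item $C_c$ has a divisor of odd degree over $k_v$ for all $v$ with at most one exception,
\item $\dim\sel(c)\le1$.
\end{enumerate}
\end{prop}

Proof. Choose admissible constants $c_v$ for $v\in\Sigma'$. By (\ref{primes.say}.1) and Chebotarev's theorem, some $\pp\notin\Sigma$ splits in $M$ and has the same class in $\operatorname{Gal}(R/k)$ as the id\`ele $(c_v)$. So there is a $c\in k^*$ that agrees with $c_v$ up to squares for $v\in\Sigma'$ and has even valuation outside $\Sigma'\cup\{\pp\}$. By (\ref{adm.cor}.2) and Paragraph \ref{primes.say}, $c$ is admissible at every place.

Among all such everywhere admissible constants, take $c$ with $\dim\sel(c)$ minimal subject to $v_0(c)$ being even. Enlarge $\Sigma$, and with it $R$, so that $c$ has even valuation outside $\Sigma'$. We claim that $\sel(c)\subset H^1(W,E)$.

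If not, some cocycle $\eta$ with class in $\sel(c)$ restricts to a nonzero equivariant homomorphism $G_M\to E$, where $G_M$ is the absolute Galois group. It is surjective since $E$ is irreducible. The image of $G_{MR}$ is a submodule of $E$. It is nonzero, since $G_k$ acts trivially on $\operatorname{Gal}(MR/M)$ and nontrivially on $E$. Thus $\eta(G_{MR})=E$.

By (\ref{primes.say}.1), some $g\in G_k$ is trivial on $R$ and acts on $M$ as an $(n-2)$-cycle $\sigma\in\Sy_n$. Multiplying $g$ by an element of $G_{MR}$, we arrange that $\eta(g)\notin(\sigma-1)E$. Chebotarev's theorem gives a prime $\pp\notin\Sigma$ whose Frobenius has the same three properties. Then $\eta_\pp\ne0$. The constant $c\pi_\pp$ is admissible everywhere, and by Lemma \ref{step.lem} it has a smaller Selmer group. This contradiction proves the claim.

If $\dim\sel(c)\le1$ we are done. Otherwise $\sel(c)=H^1(W,E)$ has dimension 2 by (\ref{group.lem}.2). Take $\pp\notin\Sigma$ that splits in $R$ and whose Frobenius is an $n$-cycle in $\Sy_n$. By (\ref{group.lem}.3) and Lemma \ref{step.lem}, $\dim\sel(c\pi_\pp)=1$. The constant $c\pi_\pp$ is admissible away from $\pp$, and it is represented at $\pp$ by (\ref{primes.say}.2). \qed

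\begin{prop}\label{rep.prop}
Let $c$ be as in Proposition \ref{twist.prop}. If $\sha(J_c)[2^\infty]$ is finite, then $q$ represents $c$ over $k(t)$.
\end{prop}

Proof. Write $C:=C_c$ and $J:=J_c$. The genus $g=n/2-1$ is odd, so a multiple of the hyperelliptic class has degree $g-1$. Thus the principal polarization of $J$ comes from a divisor defined over $k$, and the Cassels--Tate pairing is alternating \cite{PS}. By finiteness it is non-degenerate on $\sha(J)[2^\infty]$, so $\dim\sha(J)[2]$ is even. This dimension is at most $\dim\sel(c)\le1$. Hence $\sha(J)[2^\infty]=0$.

By Lemma \ref{split.lem}, the class $\alpha_C\in\br C$ vanishes over every $k_v$, and we need to show that it is zero. With $C^s$ denoting $C$ over the separable closure, we have exact sequences
$$
\br k\to\br C\to H^1(k,\pic C^s),\qquad
\z\to H^1(k,J)\to H^1(k,\pic C^s)\to0,
$$
and likewise over each $k_v$. The image $\omega\in H^1(k,J)$ of $1\in\z$ satisfies $2\omega=0$. By (\ref{twist.prop}.2) it is locally trivial at all places but at most one.

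Lift the image of $\alpha_C$ to $\beta\in H^1(k,J)$. Then $4\beta=0$, and $\beta_v\in\{0,\omega_v\}$ for every $v$. So one of $\beta$ and $\beta+\omega$ lies in $\sha(J)[4]=0$. Therefore $\alpha_C$ comes from some $\gamma\in\br k$.

Each $\gamma_v$ dies on $C_{k_v}$. By restriction and corestriction, $\gamma_v=0$ whenever $C_{k_v}$ has a divisor of degree 1. This covers all places but at most one, so $\gamma=0$ by reciprocity. \qed

\section{Unirationality in degree 0}

The next two propositions hold over any field. Together with Proposition \ref{rep.prop} they prove Theorem \ref{main.thm}.

\begin{prop}\label{model.prop}
Let $n=4m\ge8$. Assume that the Galois group is $W$ and that $q$ represents some $c\in k^*$ over $k(t)$. Then $S$ is birational over $\p^1$ to a surface $(**)$ such that $B^2-4AC$ is a nonzero constant multiple of $P$.
\end{prop}

Proof. Let $\pi:C_c\to\p^1$ be the projection and $N$ the norm form of $k(C_c)/k(t)$. Then $q\cong\langle c\rangle\perp\rho N$ for some $\rho\in k(t)^*$, and $\alpha=(cP,-c\rho)$. Since $\alpha$ is unramified away from $P$, the function $\rho$ has even order at every point that is inert in $C_c$. So $\operatorname{div}\rho=\pi_*Y$ for a divisor $Y$ of degree 0.

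For odd $j$, the form $\rho^jN$ is isometric to $\rho N$ over $k(t)$. It is a regular $\o$-valued form on the rank 2 bundle $\pi_*\o(jY)$, which has degree $-2m$.

If $jY$ were principal for some odd $j$, then $\rho$ would be a constant times a norm. The residues of $\alpha$ would then come from $k^*$, which is impossible for the group $W$. Since $J_c(k)[2]=0$, the class of $Y$ has infinite order. The Jacobian is simple over $k$, because its 2-torsion is irreducible. So the odd multiples of $Y$ are Zariski dense in $J_c$.

The bundle $\pi^*\o(m-1)$ has degree $g-1$, so we can choose an odd $j$ such that $\o(jY)\otimes\pi^*\o(m-1)$ has no sections. Then $\pi_*\o(jY)\cong\o(-m)^2$. In the corresponding basis, $-\rho^jN/c$ is a binary quadratic form whose coefficients $A,B,C$ are forms of degree $2m$. Finally $(B^2-4AC)/cP$ is a nonzero square in $k(t)$ with at most simple poles, so it is constant. \qed

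\medskip

For $n=8$, the surface $(**)$ is a quadratic family of genus 1 curves. We obtain a multi-section by Fermat's method of osculating parabolas, which is also the source of the explicit formulas in \cite[Sec.4]{KM}. Surfaces of this shape are studied in \cite{CGM} as well.

\begin{prop}\label{multi.prop}
Let $S$ be a surface $(**)$ with $n=8$, such that $P=B^2-4AC$ is separable of degree 8 with Galois group $\Sy_8$. If a smooth fiber has a $k$-point, then $S$ has a rational multi-section of degree $\le16$ and is unirational.
\end{prop}

Since $P$ is irreducible, every $k$-point of the conic bundle in Theorem \ref{main.thm} lies on a smooth fiber. The corresponding fiber of $(**)$ is smooth and has the same Brauer class, so the proposition applies.

\medskip

Proof. Move the given fiber to $t=\infty$ and write the equation as
$$
y^2=a_4t^4+a_3t^3+a_2t^2+a_1t+a_0,
$$
where the $a_i$ are quadratic forms in the homogeneous coordinates of the $x$-line. The fiber at infinity is the smooth conic $F=(w^2=a_4)$. Thus $a_4$ has distinct roots and $F\cong\p^1$.

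Set $d:=4a_2a_4-a_3^2$ and substitute
$$
y=wt^2+\frac{a_3}{2w}\,t+\frac{d}{8w^3}.
$$
The terms of degree $\ge2$ in $t$ cancel. The remaining linear equation has the solution
$$
t=\frac{d^2-64a_0a_4^3}{8a_4\bigl(8a_1a_4^2-a_3d\bigr)}.
\eqno{(\ref{multi.prop}.1)}
$$
We claim that this is a well defined, nonconstant function on the $x$-line. It has degree $\le8$, so it then gives a map $F\to S$ of degree $\le16$ over $\p^1$. The pull-back of $S$ to $F$ has a section, hence is rational, and it dominates $S$.

If $a_3$ is nonzero at some root of $a_4$, then so are $d^2-64a_0a_4^3$ and $8a_1a_4^2-a_3d$. Thus (\ref{multi.prop}.1) is well defined and has a pole there.

Otherwise $a_3$ is a constant multiple of $a_4$, and after translating $t$ we have $a_3=0$. Then $a_1\ne0$, since $P$ is not a polynomial in $t^2$. The function becomes $(a_2^2-4a_0a_4)/(4a_1a_4)$. Suppose that it equals a constant $\tau$. Then $a_4$ divides $a_2^2$, so $a_2=2\beta a_4$ with $\beta\in k$, and $a_0=\beta^2a_4-\tau a_1$. The equation is now
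$$
y^2=a_4\cdot(t^2+\beta)^2+a_1\cdot(t-\tau).
$$
So $P$ is a quadratic form in $(t^2+\beta)^2$ and $t-\tau$. It factors into two quartics over an extension of degree $\le2$, which is impossible for the group $\Sy_8$. \qed

\section{Weak approximation in degree 1}

Let $k$ be a number field and $n=7$, so that $\epsilon=1$ and $\chi(V)=1$. We now represent linear forms instead of constants. If $q$ represents a linear form $\ell$ prime to $P$, then the fiber over the root of $\ell$ has a rational point. This follows from Lemma \ref{split.lem}, since $C_\ell$ has a rational point over that root.

\begin{defn}
A finite place $v$ is {\it mild} if there is a model at $v$ such that
\begin{enumerate}
\item the divisor $(P=0)\subset\p^1_{\o_v}$ is regular, and
\item if $v\mid2$, every fiber over $\p^1(\f_v)$ has a smooth $\f_v$-point.
\end{enumerate}
An archimedean place is {\it mild} if $S(k_v)$ is connected.
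\end{defn}

\begin{thm}\label{wa.thm}
Let $S$ be a conic bundle with 7 singular fibers over a number field $k$. Then $S(k)$ is dense in $\prod_{v\ {\rm mild}}S(k_v)$. In particular, $S$ satisfies weak approximation if all places are mild.
\end{thm}

Every odd place with $v(\disc P)\le1$ is mild. A conic bundle with fewer singular fibers and a $k$-point is unirational by \cite{KM}, so we can blow up $k$-points on distinct smooth fibers until $n=7$. Thus Theorem \ref{wa.thm} implies Theorem \ref{wa.intro.thm}.

\begin{lem}\label{linear.lem}
Let $v$ be mild and let the fiber over $t_v\in\p^1(k_v)$ be smooth with a $k_v$-point. Then $q$ represents over $k_v(t)$ some nonzero linear form that vanishes at $t_v$.
\end{lem}

Proof. We use Proposition \ref{local.prop}. The complex case is trivial. If $v$ is real, the set where $q_\tau$ is definite is empty or an interval that misses $t_v$. We only need to choose the sign of the linear form correctly.

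Let $v$ be finite, and choose an integral coordinate with $t_v=0$. We look for a unit $c$ such that $q$ represents $ct$. By (\ref{fiber.lem}.1), only the points $\tau$ that reduce to $0$ matter. These impose no condition if the reduced fiber over $0$ has a smooth rational point. So assume that it is a conjugate pair of lines; then $v$ is odd.

By (\ref{fiber.lem}.2), $v(P(0))$ is even and positive. Regularity forces $P'(0)$ to be a unit. Thus $P=(t-\theta)u(t)$, where $u(0)$ is a unit and $v(\theta)$ is even. Choose $c$ so that $cu(0)$ is not a square.

Let $\tau\in K'$ reduce to $0$, with $q_\tau$ anisotropic, and let $v'$ be the normalized valuation of $K'$. Then $K'$ has odd residue degree and $v'(\tau-\theta)$ is odd, while $v'(\theta)$ is even. If $v'(\tau-\theta)>v'(\theta)$, then $c\tau P(\tau)$ has odd valuation. If $v'(\tau-\theta)<v'(\theta)$, then $(\tau-\theta)/\tau$ reduces to 1, so $c\tau P(\tau)$ is a square times $cu(0)$. In both cases it is not a square, and (\ref{fiber.lem}.3) applies. \qed

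\begin{const}\label{lattice.const}
We restate the construction of \cite[Sec.7]{KM} in terms of vector bundles. Let $H_N$ parametrize pairs $Z$ consisting of a divisor $G=(g=0)\subset\p^1$ of degree $N$, prime to $P$, and a section of $S$ over $G$. The map $H_N\to\p^N$ is smooth, since it is a Weil restriction of a smooth family of conics.

Near $G$, let $e$ be a section of $V$ that spans the given line modulo $g$ and satisfies $q(e)\equiv0\bmod g^2$. Set
$$
\Lambda_Z:=g^{-1}\bigl\{x\in\o e+gV:\ b(x,e)\equiv0\bmod g^2\bigr\}
$$
near $G$, and $\Lambda_Z:=V$ elsewhere. After completing along $G$ we can take a basis $e_1,e_2,e_3$, where $e_1\equiv e$ modulo $g^2$, the vectors $e_1,e_3$ form a hyperbolic pair, and $e_2$ is orthogonal to both. Then $\Lambda_Z=\langle e_1/g,\,e_2,\,ge_3\rangle$. It does not depend on the choice of $e$.

The form $q$ on $\Lambda_Z$ has values in $\o(1)$ and discriminant $P$, and $\chi(\Lambda_Z)=1$. For large $N$, the space $H^0(\Lambda_Z)$ is the kernel of $H^0(V(G))\to V(G)/\Lambda_Z$. As $Z$ varies, this is a map of vector bundles on $H_N$ of ranks $3N+1$ and $3N$. So $h^0(\Lambda_Z)=1$ is an open condition. On this open set a generator $z$ gives a linear form $\ell_Z:=q(z)$, which up to scalars depends algebraically on $Z$.
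\end{const}

\begin{lem}\label{lift.lem}
Let $K$ be a local field and $\ell\ne0$ a linear form, prime to $P$, that is represented by $q$ over $K(t)$. For every large $N$ there is a $Z\in H_N(K)$ with $h^0(\Lambda_Z)=1$ and $\ell_Z=\ell$ up to scalars.
\end{lem}

Proof. {\it Step 1.} At a root of $P$ we have $q=q_2\perp\langle d\rangle$, with $q_2$ unimodular and $d$ a uniformizer. By Springer's theorem, $q_2$ represents the unit $\ell$ over the completed local ring. The affine quadric $q=\ell$ is rational over $K(t)$. By weak approximation it has a point $z$ with no poles at the roots of $P$. Let $(g=0)$ be the polar divisor of $z$. Then $e:=gz$ defines a pair $Z$ with $z\in H^0(\Lambda_Z)$.

{\it Step 2.} Set $\Lambda:=\Lambda_Z$ and suppose that $h^0(\Lambda)\ge2$. Choose $x\in H^0(\Lambda)\setminus Kz$ and, by Serre duality, $0\ne\phi\in H^0(\Lambda^\vee(-2))$. Since $q(z)$ has a simple zero, $z$ vanishes nowhere. Thus $x\notin K(t)z$. Also $b(z,\cdot):\Lambda\to\o(1)$ is surjective, so $\phi$ is not a rational multiple of it. Hence neither $b(x,\cdot)$ nor $\phi$ vanishes on the generic plane $z^\perp$.

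The isotropic lines in the planes $z(\tau)^\perp$ are parametrized by the geometrically irreducible curve $C_\ell$. It has a $K$-point over the root of $\ell$, so it has infinitely many. A general one gives $\tau\in K$ and an isotropic vector $e\perp z(\tau)$ with $b(x,e)\ne0$ and $\phi(e)\ne0$.

Add $(\tau,e)$ to $Z$ and let $\Lambda'$ be the new bundle. The subsheaf $\Lambda'':=\Lambda\cap\Lambda'$ is cut out in $\Lambda$ by $b(\cdot,e)=0$ at $\tau$. It contains $z$ but not $x$, so $h^1(\Lambda'')=h^1(\Lambda)$. Therefore
$$
H^0(\Lambda'^\vee(-2))\subset H^0(\Lambda''^\vee(-2))=H^0(\Lambda^\vee(-2)),
$$
and the first space does not contain $\phi$. So $h^0(\Lambda')<h^0(\Lambda)$. Repeating this, we reach $H^0(\Lambda_Z)=Kz$.

{\it Step 3.} For large $j$, a general $u\in H^0(\Lambda_Z(j))$ vanishes nowhere, and $g':=q(u)$ is prime to $gP$. Along $(g'=0)$ we can write $u=e_1+g'e_3$ with $e_1,e_3$ a hyperbolic pair. The reflection in $u$ sends $e_1$ to $-g'e_3$ and $e_3$ to $-e_1/g'$, and it preserves $\Lambda_Z$ elsewhere. So it maps $\Lambda_Z$ isometrically onto some $\Lambda_{Z'}$ with $\deg Z'=\deg Z+2j+1$. One or two such reflections give every large degree. \qed

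\medskip

Choose the coordinate $t$ so that $P(\infty)\ne0$. Let $L=k[t]/(P)=k[\theta]$ and let $a\in L^*$ represent the residues. Call a binary form $g$ {\it soluble} if it is separable and prime to $P$, and $S$ has a section over $(g=0)$.

\begin{lem}\label{norm.lem}
Let $v$ be mild and let $g,g_0$ be soluble forms of the same degree over $k_v$. After rescaling $g$, we have $g(\theta)/g_0(\theta)=x^2-ay^2$ for some $x,y\in L\otimes k_v$.
\end{lem}

Proof. Only the factors of $L\otimes k_v$ in which $a$ is not a square matter. For real $v$ these correspond to the endpoints of the interval where $q$ is definite. The function $g/g_0$ has constant sign on the closure of that interval.

Let $v$ be finite. Scale both forms to be primitive and evaluate forms in primitive coordinates. Take a factor $k_v(\theta)$ in which $a$ is not a square, and let $\bar\theta$ be the closed point to which $\theta$ reduces. By regularity, only one irreducible factor of $P$ passes through $\bar\theta$, and $k_v(\theta)$ has residue field $\kappa(\bar\theta)$. Since the fibers are reduced, $k_v(\theta,\sqrt a)$ is unramified over $k_v(\theta)$ and the fiber over $\bar\theta$ is a conjugate pair of lines.

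It is thus enough to show that $f(\theta)$ has even valuation for every primitive irreducible soluble form $f$. This valuation is 0 unless the root $\tau$ of $f$ reduces to $\bar\theta$. In that case, computing the resultant in two ways gives
$$
v_\theta\bigl(f(\theta)\bigr)=[\kappa_\tau:\kappa(\bar\theta)]\cdot v_\tau\bigl(P(\tau)\bigr),
$$
where $v_\theta,v_\tau$ are the normalized valuations and $\kappa_\tau$ is the residue field of $k_v(\tau)$. If the first factor is odd, then the second is even by (\ref{fiber.lem}.2). \qed

\begin{say}[Proof of Theorem \ref{wa.thm}]
Let $T$ be a finite set of mild places. Points on smooth fibers are dense in $S(k_v)$, and conics with a point satisfy weak approximation. So we are given $t_v$ as in Lemma \ref{linear.lem} for $v\in T$, and we need $t_0\in\p^1(k)$ close to them such that the fiber over $t_0$ has a $k$-point.

Lemmas \ref{linear.lem} and \ref{lift.lem} give a large $N$ and points $Z_v\in H_N(k_v)$ such that $h^0(\Lambda_{Z_v})=1$ and $\ell_{Z_v}$ has root $t_v$. After a small perturbation, $Z_v$ lies over a soluble form $g_v$. By \cite{KM}, $S$ is unirational. So there is a soluble form $g_0$ of degree $N$ over $k$, for instance a product of linear forms.

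Let $\Sigma\supset T$ be a finite set of places that contains all places that are not odd. We take it so large that, outside $\Sigma$, the form $q$ is integral, the elements $P(\infty)$, $\disc P$, $a$, $g_0(\theta)$ are units, and $a$ represents the residues of the reduction of $S$. Set $g_v:=g_0$ for $v\in\Sigma\setminus T$. By Lemma \ref{norm.lem} we may write
$$
g_v(\theta)=g_0(\theta)(x_v^2-ay_v^2)\qquad\mbox{for } v\in\Sigma.
$$
Choose a place $v_1\notin\Sigma$ at which all 14 lines are rational. Then $\alpha$ vanishes over $k_{v_1}$, as in Paragraph \ref{primes.say}.

Let $D\subset k$ be the ring of elements that are integral outside $\Sigma\cup\{v_1\}$. By strong approximation it is dense in $\prod_{v\in\Sigma}k_v$. Choose $x\in D[\theta]\cap L^*$ close to the $x_v$, and then $y\in1+xD[\theta]$ close to the $y_v$. Approximating also the quotients of the $g_v$ upon division by $P$, we get $g\in D[t]$ of degree $\le N$ that is close to the $g_v$ and satisfies
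$$
g(\theta)=g_0(\theta)(x^2-ay^2).
$$

We claim that $g$, viewed as a form of degree $N$, is soluble. By the Hasse--Minkowski theorem this can be checked at each place $v$. For $v\in\Sigma$ it holds since $g$ is close to $g_v$, and at $v_1$ it is automatic. At any other place, let $\tau$ be a root of $g$ in a finite extension of $k_v$. If the fiber over $\tau$ has smooth reduction, it has a point. Otherwise $\tau$ reduces to a root of $P$, so $x^2=ay^2$ in the residue field. Since $x$ and $y$ are coprime, $a$ is a square there. The reduction is then a pair of rational lines, and again the fiber has a point.

By weak approximation on the conics over $(g=0)$, there is a $Z\in H_N(k)$ close to $Z_v$ for $v\in T$. Then $h^0(\Lambda_Z)=1$, and the root $t_0$ of $\ell_Z$ is close to the $t_v$. Since $q$ represents $\ell_Z$ over $k(t)$, the fiber over $t_0$ has a $k$-point. \qed
\end{say}

\begin{thebibliography}{CTSD94}

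\bibitem[BLR90]{BLR}
S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem[CGM25]{CGM}
A.~Casarotti, S.~Gammelgaard and A.~Massarenti, \emph{On the unirationality of conic bundles with discriminant of degree eight}, arXiv:2511.17213.

\bibitem[CTS21]{CTS}
J.-L.~Colliot-Th\'el\`ene and A.~N.~Skorobogatov, \emph{The Brauer--Grothendieck group}, Springer, 2021.

\bibitem[CTSD94]{CTSD}
J.-L.~Colliot-Th\'el\`ene and P.~Swinnerton-Dyer, \emph{Hasse principle and weak approximation for pencils of Severi--Brauer and similar varieties}, J. Reine Angew. Math. \textbf{453} (1994), 49--112.

\bibitem[DS21]{DS}
J.~Demeio and S.~Streeter, \emph{Weak approximation for del Pezzo surfaces of low degree}, arXiv:2111.11409.

\bibitem[HS16]{HS}
Y.~Harpaz and A.~N.~Skorobogatov, \emph{Hasse principle for Kummer varieties}, Algebra Number Theory \textbf{10} (2016), 813--841.

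\bibitem[KM17]{KM}
J.~Koll\'ar and M.~Mella, \emph{Quadratic families of elliptic curves and unirationality of degree 1 conic bundles}, Amer. J. Math. \textbf{139} (2017), 915--936.

\bibitem[Lam05]{Lam}
T.~Y.~Lam, \emph{Introduction to quadratic forms over fields}, Amer. Math. Soc., 2005.

\bibitem[Lic69]{Lic}
S.~Lichtenbaum, \emph{Duality theorems for curves over $p$-adic fields}, Invent. Math. \textbf{7} (1969), 120--136.

\bibitem[Mes94]{Mes}
J.-F.~Mestre, \emph{Annulation, par changement de variable, d'\'el\'ements de $\br_2(k(x))$ ayant huit p\^oles, \`a r\'esidu constant}, C. R. Acad. Sci. Paris S\'er. I \textbf{319} (1994), 1147--1149.

\bibitem[Mor23]{Mor}
A.~Morgan, \emph{Hasse principle for Kummer varieties in the case of generic 2-torsion}, arXiv:2309.02374.

\bibitem[MR10]{MR}
B.~Mazur and K.~Rubin, \emph{Ranks of twists of elliptic curves and Hilbert's tenth problem}, Invent. Math. \textbf{181} (2010), 541--575.

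\bibitem[PaS96]{PaS}
R.~Parimala and R.~Sujatha, \emph{Hasse principle for Witt groups of function fields with special reference to elliptic curves}, Duke Math. J. \textbf{85} (1996), 555--582.

\bibitem[PS99]{PS}
B.~Poonen and M.~Stoll, \emph{The Cassels--Tate pairing on polarized abelian varieties}, Ann. of Math. \textbf{150} (1999), 1109--1149.

\bibitem[Sai86]{Sai}
S.~Saito, \emph{Arithmetic on two dimensional local rings}, Invent. Math. \textbf{85} (1986), 379--414.

\bibitem[Sal88]{Sal}
P.~Salberger, \emph{Zero-cycles on rational surfaces over number fields}, Invent. Math. \textbf{91} (1988), 505--524.

\bibitem[SS91]{SS}
P.~Salberger and A.~N.~Skorobogatov, \emph{Weak approximation for surfaces defined by two quadratic forms}, Duke Math. J. \textbf{63} (1991), 517--536.

\bibitem[Tat66]{Tate}
J.~Tate, \emph{On the conjectures of Birch and Swinnerton-Dyer and a geometric analog}, S\'eminaire Bourbaki, Exp.~306, 1966.

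\bibitem[Wit34]{Witt}
E.~Witt, \emph{Zerlegung reeller algebraischer Funktionen in Quadrate. Schiefk\"orper \"uber reellem Funktionenk\"orper}, J. Reine Angew. Math. \textbf{171} (1934), 4--11.

\bibitem[Yan85]{Yan}
V.~I.~Yanchevski\u{\i}, \emph{$K$-unirationality of conic bundles and splitting fields of simple central algebras}, Dokl. Akad. Nauk BSSR \textbf{29} (1985), 1061--1064.

\end{thebibliography}

\end{document}
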